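# One Boundary Measurement Determines a Polyhedral Conductivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a body in $\mathbb R^n$, $n\ge2$, whose conductivity is piecewise constant with flat interfaces. The number, shapes and conductivities of the pieces are unknown, and they may meet in arbitrary edges and vertices. We prove that the voltage generated by one pair of point electrodes determines the conductivity. If the conductivity is known near the boundary, the voltage is needed only on an arbitrarily small patch; if the boundary is also analytic, any smooth non-analytic current may be used. Analytic currents can fail. In particular, convexity is not needed in the one-measurement problem of Friedman and Isakov. The proof splits the coupling conditions between two potentials into a Dirichlet and a Neumann problem, carries the interior cones to the boundary by reflection, and compares singular expansions there.

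## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded Lipschitz domain with connected boundary, filled with a conductor of conductivity $\gamma>0$. A boundary current $g$ generates a potential $u$ satisfying
$$\operatorname{div}(\gamma\nabla u)=0\ \text{ in }\Omega,\qquad \gamma\,\partial_\nu u=g\ \text{ on }\partial\Omega .$$
Throughout, a *current* is a non-zero finite signed measure on $\partial\Omega$ of total mass zero. A *potential* for $(\gamma,g)$ is a real function $u\in W^{1,1}(\Omega)$ that is of class $H^1$ outside every neighbourhood of $\operatorname{supp}g$ and satisfies
$$\int_\Omega\gamma\nabla u\cdot\nabla\varphi\,dx=\int_{\partial\Omega}\varphi\,dg\qquad\text{for all }\varphi\in C_0^\infty(\mathbb R^n).\tag{1.1}$$
This includes the variational solution and the potential of two point electrodes, $g=\delta_{y_+}-\delta_{y_-}$. One measurement consists of a single current and the resulting boundary voltage. We address two questions.

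**(i)** Does one measurement determine a polyhedral inclusion that is not convex?

**(ii)** Does it determine a piecewise constant conductivity when both the polyhedral partition and the values are unknown?

The first question goes back to Friedman and Isakov [11]. For $\gamma=1+(k-1)\chi_D$, they showed that any non-zero current determines a convex polyhedron $D$ whose diameter is less than its distance to $\partial\Omega$. Barceló, Fabes and Seo [5] removed the distance condition by choosing a special current; see also [3] for convex polygons and [18] for stability. For general planar polygons, Seo [20] proved uniqueness with two measurements, and Hanke [12] obtained Lipschitz stability from the same data. We know of no earlier result in which one explicit current determines every non-convex polygon or polyhedron of finite positive conductivity.

Results related to the second question use more data. All boundary measurements together determine a piecewise analytic conductivity [15]. Finitely many suffice in a prescribed finite-dimensional class [2, 13], and they may be chosen at random [1]. Their number depends on the class.

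In acoustic scattering, uniqueness with one incident wave is tied to the fact that corners scatter [6]; see [19] for corners at which several media meet. Elschner and Hu [10] reduce non-uniqueness to a coupling problem near a conic point, and observe that it yields both a Dirichlet and a Neumann problem for the Laplacian. They then compare the resulting singular expansions term by term. For the conductivity equation such a local argument cannot succeed. For example, $x_1^2-x_2^2$ is a solution whatever constant conductivity is assigned to the quadrant $\{x_1,x_2>0\}$. Exceptional corners of this kind are discussed in [8, 17].

We answer both questions affirmatively by a reflection argument. A splitting into a Dirichlet and a Neumann problem, resembling that in [10], is carried out on the faces of the set where two potentials differ. It gives a closed system of reflection rules, which expresses the potential in the whole body through mirror images of its values on that set. For cases 2 and 3 of Theorem 2.1, expansions are compared as in [10], but on $\partial\Omega$, where the potential inherits the conic expansions of interior points. These are incompatible with the usual currents.

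Reflection arguments for polyhedra appear in [11] and, for impenetrable scatterers, in [4, 9]. The use of a singularity of the data to obstruct continuation is taken from [5, 14]. The new ingredient is the closed reflection system, which passes through any number of unknown interfaces.

Section 2 states the results, and Section 3 reduces the uniqueness theorems to Lemma 3.1. That lemma is proved in Sections 4 and 5. Section 6 contains the counterexample, and the appendix bounds the number of reflections.

## 2. Main results

Let $\mathcal H$ be a finite family of affine hyperplanes. Its *cells* are the components of $\mathbb R^n\setminus\bigcup\mathcal H$; they are open and convex. Its *skeleton* $S(\mathcal H)$ is the union of the intersections of two distinct members. A *face point* of a cell $C$ is a point of $\partial C\setminus S(\mathcal H)$. The reflection in $H$ is denoted by $R_H$.

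**Definition 2.1.** A conductivity is *polyhedral* if, for some finite family $\mathcal H$, it equals a positive constant on $C\cap\Omega$ for every cell $C$.

The family $\mathcal H$ is not assumed to be known. Conductivities are identified when they agree almost everywhere.

**Theorem 2.1.** *Let $\gamma_1,\gamma_2$ be polyhedral and equal to $1$ near $\partial\Omega$, and let $u_j$ be a potential for $(\gamma_j,g)$. Suppose that $u_1=u_2$ on a non-empty open subset $\Gamma$ of $\partial\Omega$. Then $\gamma_1=\gamma_2$ in each of the following cases:*

1. *$g$ has an atom, for instance $g=\delta_{y_+}-\delta_{y_-}$;*
2. *$\partial\Omega$ is real-analytic, and $g$ is $C^\infty$ but not real-analytic;*
3. *$n=2$, $\partial\Omega$ is real-analytic, and $g$ is piecewise $C^\infty$ but not real-analytic;*
4. *$n\ge3$, $\partial\Omega$ is real-analytic, and $g\in L^1(\partial\Omega)$ vanishes on a non-empty open set.*

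Here "piecewise $C^\infty$" means smooth up to the endpoints of finitely many arcs. Cases 3 and 4 include constant current densities on finitely many separated electrodes.

**Corollary 2.1.** *For any of these currents, one measurement determines both $D$ and $k$ in $\gamma=1+(k-1)\chi_D$. Here $k>0$, $k\ne1$, and $D\Subset\Omega$ is a non-empty finite union of polyhedra, which need not be convex or connected.*

In a convex body the unknown interfaces may reach the boundary.

**Theorem 2.2.** *Let $\Omega$ be convex and $g=\delta_{y_+}-\delta_{y_-}$. Let $\gamma_1,\gamma_2$ be polyhedral, each being constant near each electrode. If corresponding potentials agree on $\partial\Omega$, then $\gamma_1=\gamma_2$.*

Analytic currents must be excluded from Theorem 2.1, even for two phases with the same known contrast.

**Theorem 2.3.** *Let $Q=(-1,1)^n$ and $2^{-1/n}<t<1$. There exist $k>1$, a domain $\Omega\supset\overline Q$ with analytic boundary, and a real-analytic current for which the inclusions $tQ$ and $Q\setminus\overline{tQ}$ of conductivity $k$ produce the same voltage on $\partial\Omega$.*

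## 3. Proofs of Theorems 2.1 and 2.2

Fix a family $\mathcal H$ that is admissible for both conductivities. We begin with the classical method of images.

**Proposition 3.1.** *Let $B$ be a ball centred on a hyperplane $H$, with halves $B^\pm$, and put $R=R_H$. Let $u\in H^1(B)$ solve $\operatorname{div}(\gamma\nabla u)=0$, where $\gamma$ equals the constant $\gamma^\pm>0$ in $B^\pm$. Then $u|_{B^+}$ has a harmonic extension $\tilde u$ to $B$, given by*
$$\tilde u=\frac{2\gamma^-}{\gamma^++\gamma^-}\,u+\frac{\gamma^+-\gamma^-}{\gamma^++\gamma^-}\,u\circ R\qquad\text{in }B^-.\tag{3.1}$$

*Proof.* In $B^+$, the harmonic function $u-u\circ R$ has zero trace on $H$. Testing the equation with even functions shows that $\gamma^+u+\gamma^-u\circ R$ has zero Neumann data. The odd extension of the first function and the even extension of the second are therefore harmonic. Expressing $u|_{B^+}$ through these two functions gives (3.1). $\square$

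Solving (3.1) for $u$ gives constants $\alpha,\beta$ with $\alpha+\beta=1$ such that
$$u=\alpha\,\tilde u+\beta\,\tilde u\circ R\qquad\text{in }B^-.\tag{3.2}$$
Call the components of $\Omega\setminus\bigcup\mathcal H$ *pieces*. Two pieces are *adjacent* if they contain the two halves of a ball in $\Omega$ centred at a face point. Since $\Omega\setminus S(\mathcal H)$ is connected, any two pieces are joined by a chain of adjacent ones. By (3.2), a potential that is constant in one piece is constant in $\Omega$.

**Proposition 3.2.** *Suppose that $u$ is a potential for both $(\gamma_1,g)$ and $(\gamma_2,g)$, and that $\gamma_1=\gamma_2$ near $\operatorname{supp}g$. Then $\gamma_1=\gamma_2$.*

*Proof.* Let $A$ be the union of the pieces where $\gamma_1\ne\gamma_2$. We claim that
$$\int_A\gamma_2\nabla u\cdot\nabla\varphi\,dx=0\qquad\text{for all }\varphi\in C_0^\infty(\mathbb R^n\setminus S(\mathcal H)).\tag{3.3}$$
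By a partition of unity, we may assume that $\varphi$ is supported in a ball $B$ that misses $\operatorname{supp}g$ and meets at most two cells $C,C'$. If $B\cap\Omega$ lies in $A$ up to a null set, then (3.3) is (1.1). If it misses $A$, there is nothing to prove.

In the remaining case, say $C\cap\Omega\subset A$ and $C'\cap A=\emptyset$. Let $I,I'$ be the integrals of $\nabla u\cdot\nabla\varphi$ over $C\cap\Omega$ and $C'\cap\Omega$. Then $\gamma_j(C)I+\gamma_j(C')I'=0$ for $j=1,2$. Subtracting gives $I=0$, which proves (3.3).

The skeleton has codimension two, so the test functions in (3.3) are dense in $H^1(\mathbb R^n)$. Moreover, $u|_A$ is the restriction of a function in $H^1(\mathbb R^n)$. Hence $\nabla u=0$ in $A$. If $A\neq\emptyset$, then $u$ is constant and $g=0$, which is excluded. $\square$

It remains to treat $u_1\not\equiv u_2$. Let $\mathcal E$ be the set of cells $C$ such that $u_1\not\equiv u_2$ in $C\cap\Omega$.

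**Assumption (a).** The set $\mathcal E$ is non-empty. Every $C\in\mathcal E$ lies in $\Omega$ together with its face points, and $u_1,u_2\in H^1(C)$.

Both theorems follow from the next lemma.

**Lemma 3.1.** *Let Assumption (a) hold, and let $\gamma_1$ be constant near $y\in\partial\Omega$. Then $y$ has a neighbourhood $V$ such that*

**(i)** *$u_1\in H^1(\Omega\cap V)$;*

**(ii)** *$u_1$ extends harmonically across every point of $(\partial\Omega\cap V)\setminus Z$, where $Z$ is a finite union of affine subspaces of dimension $n-2$.*

*If in addition $\overline C\subset\Omega$ for all $C\in\mathcal E$, then $u_1$ extends harmonically across $y$ whenever*

**(iii)** *$u_1$ is $C^\infty$ up to the boundary near $y$, or*

**(iv)** *$n=2$, and near $y$ the boundary is $C^\infty$ and $g$ is piecewise $C^\infty$.*

We also use uniqueness for the Cauchy problem in the following form.

**(U)** Suppose that $w\in W^{1,1}(\Omega)$ has zero trace near $z\in\partial\Omega$, and that $\int_\Omega\nabla w\cdot\nabla\varphi\,dx=0$ for all test functions supported near $z$. Then $w=0$ near $z$.

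Indeed, the extension of $w$ by zero is harmonic near $z$ by Weyl's lemma, and it vanishes on an open set.

**Proof of Theorem 2.1.** By (U), $u_1=u_2$ near a point of $\Gamma$. Both functions are harmonic near the connected set $\partial\Omega$, so they agree near all of $\partial\Omega$. By Proposition 3.2, it suffices to show that $u_1\not\equiv u_2$ is impossible.

Add the hyperplanes of a fine grid to $\mathcal H$, so that every $C\in\mathcal E$ has its closure in $\Omega$. Then Lemma 3.1 applies at every boundary point. By compactness, $u_1\in H^1(\Omega)$, and (ii) holds on all of $\partial\Omega$ with a single set $Z$.

*Case 1.* Let $g(\{y\})\neq0$. Since $n\ge2$, there are test functions $0\le\varphi_i\le1$ with $\varphi_i(y)=1$, supports shrinking to $y$, and $\|\nabla\varphi_i\|_{L^2}\to0$. Inserting them in (1.1) gives $g(\{y\})=0$, a contradiction.

*Cases 2 and 3.* In case 2, elliptic regularity shows that $u_1$ is smooth up to the boundary. By (iii) or (iv), respectively, $u_1$ extends harmonically across every boundary point. Hence $g=\partial_\nu u_1$ is analytic, a contradiction.

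*Case 4.* Let $L$ be one of the subspaces forming $Z$. By analyticity, the interior of $L\cap\partial\Omega$ in $L$ is closed in $L$. It is therefore empty, because $L$ is unbounded. Thus $L\cap\partial\Omega$ is locally the zero set of a non-trivial analytic function on $L$.

It follows that the closed set $Z\cap\partial\Omega$ has zero $(n-2)$-dimensional Hausdorff measure, so $\partial\Omega\setminus Z$ is connected. On this set $g$ is analytic by (ii), and it vanishes on an open subset. Hence $g=0$, a contradiction. $\square$

**Proof of Theorem 2.2.** Statement (U) applies to $u_1-u_2$ at every boundary point other than $y_\pm$ near which both conductivities are constant. In particular, $u_1=u_2$ near each electrode. Testing (1.1) there shows that $\gamma_1=\gamma_2$ near the electrodes. By Proposition 3.2, we again need only exclude $\mathcal E\ne\emptyset$.

Let $C\in\mathcal E$. If $C$ met $\partial\Omega$, then (U) would give $u_1=u_2$ in the convex set $C\cap\Omega$. Hence $C\subset\Omega$. If a face point of $C$ lay on $\partial\Omega$, convexity would force $\Omega$ and $C$ to coincide near it, and (U) would give the same contradiction. Finally, $y_\pm\notin\overline C$, so $u_1,u_2\in H^1(C)$.

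Thus Assumption (a) holds. By Lemma 3.1 (i), $u_1$ has finite energy near $y_+$. This is impossible, as in case 1 above. $\square$

**Remark 3.1.** The electrodes in Theorem 2.2 cannot be allowed to lie on interfaces. Take a ball centred at the origin with both electrodes on $\{x_1=0\}$, and let $\gamma$ equal $a$ and $b$ in the two half-balls. By symmetry, the potential depends only on $a+b$.

**Remark 3.2.** The hollow cube in Theorem 2.3 has a disconnected complement. We do not decide whether every analytic current determines an inclusion with connected complement.

## 4. Coupled potentials can be continued by reflection

Assumption (a) is in force throughout this section and the next.

### 4.1. Splitting of the coupling conditions

The following lemma continues $u_1$ and $u_2$ across a face using only their values in cells of $\mathcal E$.

**Lemma 4.1.** *Let $z\in H$ be a face point of $C\in\mathcal E$, let $C'$ be the cell on the other side, and put $R=R_H$. For $j=1,2$, the function $u_j|_C$ extends harmonically to a ball about $z$. On the side of $C'$, the extension is a linear combination of*

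- *$u_j$ and $u_j\circ R$, if $C'\in\mathcal E$;*
- *$u_1\circ R$ and $u_2\circ R$, if $C'\notin\mathcal E$.*

*The coefficients depend only on $j$, $C$ and $C'$.*

*Proof.* The first case is Proposition 3.1. In the second, $u_1=u_2$ on the side of $C'$. Put
$$a=\frac{\gamma_1(C)}{\gamma_1(C')},\qquad b=\frac{\gamma_2(C)}{\gamma_2(C')},\qquad v_D=u_1-u_2,\qquad v_N=au_1-bu_2\quad\text{in }C.$$
Both $v_D$ and $v_N$ are harmonic, and $v_D$ has zero trace on $H$ near $z$. Divide the weak equation for $u_j$ by $\gamma_j(C')$ and subtract the two equations. The integrals over $C'$ cancel, so $v_N$ has zero Neumann data near $z$.

If $a=b$, then $v_D$ has zero Cauchy data and vanishes in $C$, contrary to $C\in\mathcal E$. Hence $a\ne b$, and
$$u_1=\frac{v_N-bv_D}{a-b},\qquad u_2=\frac{v_N-av_D}{a-b}\qquad\text{in }C.$$
Extending $v_D$ oddly and $v_N$ evenly, we obtain the harmonic extensions
$$\tilde u_1=\frac{(a+b)u_1-2bu_2}{a-b}\circ R,\qquad \tilde u_2=\frac{2au_1-(a+b)u_2}{a-b}\circ R.\qquad\square$$

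### 4.2. Sums of images

An *image* is a function $u_j\circ T$ considered on $T^{-1}(C)$, where $j\in\{1,2\}$, $C\in\mathcal E$ and $T$ is an isometry of $\mathbb R^n$. An *image sum* $s$ is a finite linear combination of images, considered on the intersection $D(s)$ of their domains. The set $D(s)$ is open and convex. The function $s$ is harmonic there and belongs to $H^1(D(s))$.

**Proposition 4.1.** *Let $U$ be a bounded open set that is star-shaped with respect to every point of a ball $B\subset U$. Let $h$ be harmonic in $U$ and equal to an image sum in $B$. Then there are finitely many image sums $s_1,\dots,s_M$, and an open set $U'\subset U$ of full measure, such that $h$ coincides with one of the $s_i$ near each point of $U'$.*

*Proof.* **Step 1.** Let $N$ be the bound of Proposition A.1 for broken rays of length at most $\operatorname{diam}U$ in $\overline\Omega$. Let $\mathcal T$ be the finite set of isometries $R_{H_m}\cdots R_{H_1}T$, where $0\le m\le N$, $H_i\in\mathcal H$, and $T$ occurs in the given sum. Put
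$$\mathcal H'=\{T^{-1}(H):T\in\mathcal T,\ H\in\mathcal H\}.$$
Choose $p\in B\setminus\bigcup\mathcal H'$. Obtain $U'$ from $U$ by removing the members of $\mathcal H'$ and the finitely many hyperplanes spanned by $p$ and a subspace of the skeleton $S(\mathcal H')$.

For $q\in U'$, the segment $[p,q]$ lies in $U$. It meets $\bigcup\mathcal H'$ in finitely many points, each lying on exactly one hyperplane, and every crossing is transversal.

**Step 2.** We move from $p$ to $q$ and update the sum at each crossing point $x$. Suppose that $h$ equals an image sum $s$ near the part of the segment just before $x$, and that all isometries in $s$ belong to $\mathcal T$.

Consider a term $u_j\circ T$ of $s$, with cell $C$. If $T(x)\in C$, we keep the term. Otherwise $T(x)$ is a face point of $C$, since $x\notin S(\mathcal H')$. By Lemma 4.1, the term then extends harmonically near $x$. Beyond $x$, its extension is a combination of two images, each with isometry $T$ or $R_HT$. We replace the term by this combination.

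In this way $s$ extends harmonically to a ball about $x$, and the extension equals $h$ by analyticity. Provided the new isometries belong to $\mathcal T$, the segment stays in the domain of the new sum until the next crossing. The new sum equals $h$ near that part of the segment, again by analyticity.

**Step 3.** Follow an initial term and one of its descendants at each replacement. Let $x(\tau)$ be the unit-speed parametrization of the segment and $T_\tau$ the current isometry. Then $\tau\mapsto T_\tau(x(\tau))$ is a broken ray in $\overline\Omega$, in the sense of the appendix, and each replacement is a hit.

Hence no line of descent undergoes more than $N$ replacements. This shows inductively that all isometries belong to $\mathcal T$, so the procedure reaches $q$.

Each initial term has at most $2^N$ descendants. Their coefficients are products of the initial coefficient and at most $N$ numbers from a fixed finite set. Thus only finitely many final sums occur as $q$ ranges over $U'$. $\square$

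### 4.3. Proof of Lemma 3.1 (i) and (ii)

**Step 1.** Call a harmonic function on a connected open set *representable* if it equals an image sum on some ball. Applying Proposition 4.1 along chains of balls shows that such a function is locally an image sum on a dense open subset.

The function $u_1$ is trivially representable in each $C\in\mathcal E$. Suppose that it is representable in a piece $W$, and let $W'$ be adjacent to $W$. The extension $\tilde u_1$ of Proposition 3.1 is then locally an image sum on a dense open subset of the ball in question. The same is true of $\tilde u_1\circ R$. By (3.2), $u_1$ is representable in $W'$.

It follows that $u_1$ is locally an image sum on a dense open subset of $\Omega$.

**Step 2.** Since $\Omega$ is Lipschitz, every boundary point has arbitrarily small neighbourhoods $V$ for which $\Omega\cap V$ is star-shaped with respect to a ball. Choose such a neighbourhood of $y$, with $\gamma_1$ constant in $U=\Omega\cap V$.

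By Step 1, we may shrink the ball so that $u_1$ is an image sum on it. Let $s_1,\dots,s_M$ be given by Proposition 4.1 for $h=u_1$. Then
$$\|u_1\|_{H^1(U)}^2\le\sum_{i=1}^M\|s_i\|^2_{H^1(D(s_i))}<\infty,$$
which proves (i).

**Step 3.** Let $\mathcal H^*$ consist of the hyperplanes $T^{-1}(H)$, where $H\in\mathcal H$ and $T$ occurs in some $s_i$. Put $Z=S(\mathcal H^*)$, and let $z\in(\partial\Omega\cap V)\setminus Z$.

If $z\in\overline{D(s_i)}$, then for each term of $s_i$ the point $T(z)$ lies in the corresponding cell or is one of its face points. By Lemma 4.1, $s_i$ extends harmonically to a ball about $z$.

Choose a neighbourhood $V'\subset V$ of $z$ that lies in all these balls, misses the remaining sets $D(s_i)$, and has $\Omega\cap V'$ connected. On an open subset of $\Omega\cap V'$, the function $u_1$ equals one of the extended sums. By analyticity they agree in all of $\Omega\cap V'$, which proves (ii). $\square$

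## 5. Boundary singularities are conic singularities

### 5.1. Expansion of a potential in a cone

We need the self-adjoint case of Kondratiev's expansion [16]. Its essential features are convergence and the absence of logarithms.

**Proposition 5.1.** *Let $\gamma$ depend only on $\theta=x/|x|$ and be bounded above and below by positive constants. Let $u$ be an $H^1$ solution of $\operatorname{div}(\gamma\nabla u)=0$ near the origin. Then there are $\rho>0$ and a set $\Lambda\subset[0,\infty)$ with no finite accumulation point such that*
$$u(r\theta)=\sum_{\lambda\in\Lambda}r^\lambda\phi_\lambda(\theta)\quad(0<r<\rho),\qquad\sum_{\lambda\in\Lambda}\rho^\lambda\|\phi_\lambda\|_{L^2}<\infty.\tag{5.1}$$
*Each term solves the equation, and $\phi_0$ is constant.*

*Proof.* Let $\psi_i$, $i\ge0$, be an orthonormal basis of $L^2(\mathbb S^{n-1},\gamma\,d\theta)$ consisting of eigenfunctions of the form $\int\gamma|\nabla_\theta\psi|^2d\theta$. Write the eigenvalues as $\lambda_i(\lambda_i+n-2)$ with $\lambda_i\ge0$. Min–max comparison with the case $\gamma=1$ gives $\lambda_i\ge c\,i^{1/(n-1)}$ with $c>0$.

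The coefficients $a_i(r)=\int u(r\theta)\psi_i\,\gamma\,d\theta$ satisfy
$$r^2a_i''+(n-1)ra_i'=\lambda_i(\lambda_i+n-2)a_i .$$
Finite energy excludes the singular solution, so $a_i(r)=b_ir^{\lambda_i}$. Bessel's inequality on a small sphere of radius $\rho_0$ gives $|b_i|\le C\rho_0^{-\lambda_i}$. Taking $\rho<\rho_0$ and collecting equal exponents proves (5.1). $\square$

### 5.2. Proof of Lemma 3.1 (iii) and (iv)

Place the origin at $y$.

**Step 1.** Choose an open convex cone $K$ with vertex $0$, and a number $\epsilon>0$, such that $K_\epsilon=K\cap B_\epsilon(0)$ lies in $U$ and misses $\bigcup\mathcal H^*$. Some $s_i$ equals $u_1$ on an open subset of $K_\epsilon$. The connected set $K_\epsilon$ then lies in $D(s_i)$, and $u_1=s_i$ throughout it.

Let $u_j\circ T$ be a term of $s_i$, with cell $C$. Then $T(0)\in\overline C\subset\Omega$. Near $T(0)$ the conductivity $\gamma_j$ depends only on the direction, so Proposition 5.1 applies there.

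Adding these finitely many expansions shows that **$u_1$ has an expansion (5.1) in $K$ near the origin.** The norms are now taken over $K\cap\mathbb S^{n-1}$, and every term is harmonic in $K$.

**Step 2.** Suppose that $u_1$ is smooth up to the boundary, and let $P_m$ be its homogeneous Taylor polynomial of degree $m$ at $0$. Put $P_\lambda=0$ for non-integer $\lambda$, and $\phi_\lambda=0$ for $\lambda\notin\Lambda$.

We compare the two expansions in increasing order of the exponents, as in [10]. Suppose that their terms of degree less than $\lambda$ agree. Subtract these terms, divide by $r^\lambda$, and let $r\to0$ in $L^2(K\cap\mathbb S^{n-1})$. This gives $\phi_\lambda=P_\lambda$. Hence all non-integer terms vanish, each $P_m$ is harmonic, and
$$\|P_m\|_{L^2(K\cap\mathbb S^{n-1})}\le C\rho^{-m}.$$

Take $x_0$ with $|x_0|=1/2$ and $\delta>0$ such that $B_{2\delta}(x_0)\subset K\cap B_1(0)$. The mean value property gives $|P_m|\le C\rho^{-m}$ in $B_\delta(x_0)$, with $C$ independent of $m$.

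Chebyshev's inequality states that $|p(\tau)|\le(2|\tau|)^m\max_{[-1,1]}|p|$ for $|\tau|\ge1$ and every polynomial $p$ of degree at most $m$. Applying it on lines through $x_0$ yields
$$\sup_{B_1(0)}|P_m|\le C\Big(\frac{3}{\delta\rho}\Big)^m.$$
Thus $\sum P_m$ converges near $0$ to a harmonic function. This function equals $u_1$ in $K$ near $0$, and hence in $\Omega$ near $0$. This proves (iii).

**Step 3.** Let $n=2$, and use a complex coordinate $z$ in which the outward normal at $0$ is $-i$. The terms found in Step 1 have the form $\operatorname{Re}(c_\lambda z^\lambda)$.

We have $|c_\lambda|\le C\|\phi_\lambda\|_{L^2}$ uniformly for positive $\lambda\in\Lambda$. Indeed, the Gram matrix of $\cos\lambda\theta$ and $\sin\lambda\theta$ on a fixed arc is positive definite, is continuous in $\lambda>0$, and has a positive definite limit as $\lambda\to\infty$.

Therefore $F(z)=\sum c_\lambda z^\lambda$ converges for small $|z|$ and $-\pi/2<\arg z<3\pi/2$. By analyticity, $u_1=\operatorname{Re}F$ in $\Omega$ near $0$.

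Suppose that some non-integer exponent has a non-zero coefficient, and let $\lambda$ be the smallest one. Subtract from $u_1$ the harmonic polynomial formed by the lower terms. The normal derivative of the remainder is piecewise smooth. On the two boundary arcs issuing from $0$ it equals, respectively,
$$\lambda r^{\lambda-1}\big(\operatorname{Im}c_\lambda+o(1)\big)\qquad\text{and}\qquad\lambda r^{\lambda-1}\big(\operatorname{Im}(c_\lambda e^{i\pi(\lambda-1)})+o(1)\big).$$

A function that is smooth up to an endpoint cannot have a leading term of non-integer order there. So both imaginary parts vanish. Since $\sin\pi\lambda\ne0$, this gives $c_\lambda=0$, a contradiction. Hence $F$ is a power series, which proves (iv). $\square$

## 6. Analytic currents may fail

This section proves Theorem 2.3. We find $k$ by an eigenvalue crossing argument, in the spirit of the existence proofs for transmission eigenvalues [7].

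Put $A=Q\setminus\overline{tQ}$, and let $\gamma_1=1+(k-1)\chi_A$ and $\gamma_2=1+(k-1)\chi_{tQ}$. On $X=H^{1/2}(\partial Q)/\mathbb R$, define the quadratic forms
$$E_j(f)=\min_{v|_{\partial Q}=f}\int_Q\gamma_j|\nabla v|^2dx,\qquad q_k=E_1-E_2 .$$
They depend continuously on $k$ in norm. Hence $m(k)=\inf_{\|f\|_X=1}q_k(f)$ is continuous for $k>1$.

**Step 1.** Take $f=x_1$. Using $x_1$ as a competitor gives
$$E_1(f)\le|Q|\big(1+(k-1)(1-t^n)\big).$$
Every competitor satisfies $\int_Q\partial_1v\,dx=|Q|$. The Cauchy–Schwarz inequality therefore gives
$$E_2(f)\ge\frac{|Q|^2}{\int_Q\gamma_2^{-1}dx}\ge|Q|\big(1+t^n(1-1/k)\big).$$
Thus $m(k)<0$ for $1<k<t^n/(1-t^n)$. This interval is non-empty because $t^n>1/2$.

**Step 2.** For general $f$, let $v$ be the minimizer for $E_1$, with the additive constant chosen so that $\int_Av\,dx=0$. Choose a smooth function $0\le\eta\le1$ that equals $1$ near $\partial Q$ and $0$ on $tQ$. Using $\eta v$ as a competitor for $E_2$ and applying Young's inequality gives
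$$q_k(f)\ge\frac{k-1}{2}\int_A|\nabla v|^2dx-\frac{k+1}{k-1}\,\|\nabla\eta\|_\infty^2\int_Av^2dx.\tag{6.1}$$
By the Poincaré and trace inequalities on $A$, we have $m(k)>0$ for large $k$. Fix $k$ with $m(k)=0$.

A normalized minimizing sequence has a subsequence converging weakly to some $f\in X$. The corresponding functions $v$ converge in $L^2(A)$, so (6.1) and the trace inequality show that $f\ne0$.

Since $q_k\ge0$, it is weakly lower semicontinuous. Hence $q_k(f)=0$, and $f$ lies in the kernel of the associated bilinear form. The minimizers $v_1,v_2$ for $E_1(f),E_2(f)$ are therefore non-constant and satisfy
$$v_1=v_2,\qquad k\,\partial_\nu v_1=\partial_\nu v_2\qquad\text{on }\partial Q.\tag{6.2}$$

**Step 3.** The functions $v_1-v_2$ and $kv_1-v_2$ are harmonic in $A$. By (6.2), they have zero Dirichlet and zero Neumann data on $\partial Q$, respectively. Successive reflections in the faces of the cube extend both harmonically to $(2-t)Q\setminus\overline{tQ}$. Since $k\ne1$, the function $v_2$ extends to this set as well.

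Let $u_2$ be this extension of $v_2$. Put $u_1=v_1$ in $Q$ and $u_1=u_2$ outside $Q$. By (6.2), $\operatorname{div}(\gamma_j\nabla u_j)=0$ in $(2-t)Q$ for $j=1,2$.

Finally, take
$$\Omega=\{x_1^{2\ell}+\dots+x_n^{2\ell}<\sigma^{2\ell}\},\qquad 1<\sigma<2-t,\quad\sigma^{2\ell}>n.$$
Then $\overline Q\subset\Omega\Subset(2-t)Q$, and the two potentials coincide near $\partial\Omega$. Their common current is analytic. It is non-zero because $u_2$ is not constant. $\square$

## Appendix

A *broken ray* for $\mathcal H$ is a unit-speed polygonal path that meets $\bigcup\mathcal H$ at finitely many times, called *hits*, and changes direction only at hits. At each hit it lies on exactly one hyperplane, and it either passes straight through or is reflected specularly.

The following bound adapts Sinai's theorem on billiards in a polyhedral angle [21] to rays that may also cross the walls.

**Proposition A.1.** *For every compact set $E$ and every $L>0$, there is a number $N$ such that each broken ray in $E$ of length at most $L$ has at most $N$ hits.*

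*Proof.* Suppose first that all hyperplanes contain the origin. We prove a bound independent of $E$ and $L$, by induction on the number of hyperplanes. For one hyperplane there is at most one hit.

For several hyperplanes, project onto the span of their normals. The projected path has constant speed. If this speed is zero, there are no hits; otherwise we normalize it to one. We may thus assume that $\bigcap\mathcal H=\{0\}$. The ray then avoids the origin, since a hit lies on only one hyperplane.

Reflections preserve $x\cdot\dot x$. Therefore
$$|x(\tau)|^2=(\tau-\tau_0)^2+d^2$$
for some constants $\tau_0$ and $d\ge0$. The spherical path $x/|x|$ has speed $d/((\tau-\tau_0)^2+d^2)$, so its length is at most $\pi$.

The complements of the hyperplanes form an open cover of the unit sphere. Hence there is $\delta>0$, depending only on $\mathcal H$, such that every spherical path of length at most $\delta$ misses at least one hyperplane. The ray splits into at most $\pi/\delta+1$ parts, each of which is a broken ray for a smaller family. This completes the induction.

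For general $\mathcal H$, cover $E$ by finitely many balls, each meeting only hyperplanes through its centre. Choose $\delta>0$ smaller than a Lebesgue number of this cover. The ray splits into at most $L/\delta+1$ parts, each lying in one ball, and the first case applies to each part. $\square$
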